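# Approximate degree lifts through every sufficiently hard gadget

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a composition theorem for the approximate $\gamma_2$ norm, which is essentially approximate rank and lower bounds quantum communication. For every Boolean function $f$ on $m$ bits and every two-party gadget $G$ with $\tilde\gamma_2(G)\ge(\log 4m)^C$,
$$\log\tilde\gamma_2(f\circ G)=\Omega\big(\widetilde{\deg}(f)\cdot\log\tilde\gamma_2(G)\big).$$
Both functions may be partial, and no structure is assumed of either. The hypothesis is optimal up to the constant $C$: the conclusion fails for some total $f$ and $G$ with $\tilde\gamma_2(G)=\Omega(\log m)$. The proof is complex-analytic and uses block averaging, as Kretschmer did for the AND-OR tree.

## 1. Introduction

Throughout, $\log$ has base 2. Let $g:\Omega\to\{1,-1,*\}$ be a partial function on a finite set. We call $g$ *nonconstant* if it takes both values $\pm1$. A real function $p$ *$\delta$-approximates* $g$ if $|p-g|\le\delta$ on the domain of $g$ and $|p|\le1+\delta$ everywhere.

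For $f$ on $\{\pm1\}^m$, let $\deg_\delta(f)$ be the least degree of a $\delta$-approximant, and let $\widetilde{\deg}=\deg_{1/3}$. For a complex matrix $M$, define
$$\gamma_2(M)=\min\Big\{\max_x\|u_x\|_2\max_y\|v_y\|_2:\ M_{xy}=\sum_k u_x(k)v_y(k)\Big\}.$$
For a partial sign matrix $G$, let $\tilde\gamma_2(G)$ and $\widetilde{\mathrm{rk}}(G)$ be the least $\gamma_2$ norm and the least rank of a $1/3$-approximant. Bounded-error quantum communication with shared entanglement satisfies $\mathrm Q^*(G)\ge\Omega(\log\tilde\gamma_2(G))-O(1)$ [LiS].

The composition $(f\circ g)(\omega_1,\dots,\omega_m)=f(g(\omega_1),\dots,g(\omega_m))$ is defined when all the values involved are defined. The composition problem for approximate rank asks for which $f$ and $G$
$$\log\tilde\gamma_2(f\circ G)=\Omega\big(\widetilde{\deg}(f)\cdot\log\tilde\gamma_2(G)\big).\tag{$*$}$$
This is the communication counterpart of the approximate degree composition conjecture.

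### Previous results

Write $d=\widetilde{\deg}(f)$. Earlier communication results restrict either $f$ or $G$.

* **Special outer functions.** Sherstov [S12] proved $(*)$ for parity. Ben-David, Bouland, Garg and Kothari [BBGK] proved it for OR up to polylogarithmic factors. For symmetric $f$ they obtained $d^{1-o(1)}\log\tilde\gamma_2(G)$.
* **Special gadgets.** The pattern matrix method [S11] and the block composition method [SZ] give $\Omega(d)$ for suitable gadgets. Lee and Zhang [LZ] extended these methods to gadgets whose rows and columns all sum to zero, and to gadgets of discrepancy $O(d/m)$. These results measure the gadget by its discrepancy. But $\log(1/\mathrm{disc}(G))$ can be exponentially smaller than $\log\tilde\gamma_2(G)$, as it is for disjointness.
* **The query setting.** Pednekar and Podder [PP] recently proved $\widetilde{\deg}(f\circ g)=\Omega(\widetilde{\deg}(f)\,\widetilde{\deg}(g))$ for all total $f,g$. Their proof builds an operator from the nested linear spaces of polynomials of bounded degree. Matrices of bounded rank or norm do not form linear spaces.

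### New results

**Theorem 1.** There are absolute constants $c,C>0$ with the following property. Let $f$ be a nonconstant partial function on $m$ bits, let $d=\widetilde{\deg}(f)$, and let $G$ be a partial sign matrix with
$$\tilde\gamma_2(G)\ge\big(\log(4m/d)\big)^C .$$
Then
$$\log\tilde\gamma_2(f\circ G)\ge c\,d\log\tilde\gamma_2(G).$$
In particular, $\mathrm Q^*(f\circ G)=\Omega(d\log\tilde\gamma_2(G))$.

So it suffices that $\log\tilde\gamma_2(G)$ exceed a constant multiple of $\log\log 4m$. When $d=\Omega(m)$, a large constant suffices. Once $\tilde\gamma_2(G)$ is polynomially large, the bound is tight.

**Theorem 2.** Let $f,m,d$ be as above, and let $G$ be total with $b$-bit inputs. For an absolute constant $C'$:

1. If $\tilde\gamma_2(G)\ge(4m/d)^{C'}$, then $\log\tilde\gamma_2(f\circ G)=\Theta(d\log\tilde\gamma_2(G))$.
2. If $f$ is total and $\widetilde{\mathrm{rk}}(G)\ge(2mb)^{C'}$, then $\log\widetilde{\mathrm{rk}}(f\circ G)=\Theta(d\log\widetilde{\mathrm{rk}}(G))$.

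The hypothesis of Theorem 1 is necessary up to the exponent. Define $\mathrm{GT}_N(x,y)=\operatorname{sgn}(x-y+\frac12)$ for $x,y\in\{1,\dots,N\}$.

**Theorem 3.** For all $2\le N\le m$, we have $\tilde\gamma_2(\mathrm{GT}_N)\ge\frac2{3\pi}\ln N$, and there is a total $f$ on $m$ bits with
$$\widetilde{\deg}(f)=\Omega(m/N^5),\qquad \mathrm Q^*(f\circ \mathrm{GT}_N)=O(N^2\sqrt m\log^2m).$$

For $N\le m^{1/20}$ this gives $\tilde\gamma_2(G)=\Omega(\log(4m/d))$, yet $\log\tilde\gamma_2(f\circ G)=o(d)$. In particular, no constant lower bound on $\tilde\gamma_2(G)$ implies $(*)$, even for total functions.

Our proof applies to other submultiplicative norms as well. Section 5 derives composition for the approximate spectral norm, and extends the theorem of [PP] to all partial functions.

### Method

Kretschmer [K] lower bounds the AND-OR tree in two steps. First, he averages each block down to one continuous variable, obtaining a polynomial that remains controlled away from the Boolean points. He calls this *robust symmetrization*. Second, following [AKKT], he uses Laurent polynomials to make a pair of variables enter only through their ratio.

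We use the first idea over the complex numbers. We average each block against
$$\nu_w=\tfrac{1+w}2\,\nu_++\tfrac{1-w}2\,\nu_-\qquad(w\in\mathbb C),$$
where $\nu_\pm$ is a distribution on $G^{-1}(\pm1)$. We show that $\nu_\pm$ can be chosen so that the resulting polynomial is controlled for all $|w|\le8$.

If no choice works, minimax expresses $G$ as the outcome of comparing a few functions of low complexity. Their common scale varies from input to input, which obstructs turning the comparison into an approximant. We cancel the scale using Laurent monomials with imaginary exponents, $X_1^{\,i}X_0^{-i}$. These depend only on a ratio, a resemblance to Kretschmer's second step, and cost only a polylogarithm of the range of scales. This is the source of the threshold in Theorem 1.

The analytic framework is Calderón's complex interpolation. The final step, truncating the Taylor expansion of the averaged function, also appears in [PP].

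## 2. The general theorem

We use the bilinear pairing $\langle\phi,p\rangle=\sum_\omega\phi(\omega)p(\omega)$ on $\mathbb C^\Omega$, and a star denotes the dual norm. An *algebra norm* is a norm on $\mathbb C^\Omega$ satisfying
$$\|pq\|_A\le\|p\|_A\|q\|_A,\qquad\|1\|_A=1,\qquad\|\bar p\|_A=\|p\|_A,$$
where products are pointwise. Multiplying $p$ by the indicator of a point shows that $\|p\|_\infty\le\|p\|_A$.

A norm $B$ on $\mathbb C^{\Omega^m}$ is *compatible* with $A$ if
$$\|\phi_1\otimes\dots\otimes\phi_m\|_B^*\le\prod_j\|\phi_j\|_A^*\qquad\text{for all }\phi_1,\dots,\phi_m\in\mathbb C^\Omega.$$
Let $\tilde A(g)$ be the least $A$-norm of a $1/3$-approximant of $g$, and define $\tilde B$ likewise.

**Theorem 4.** There are absolute constants $c,C>0$ with the following property. Let $A$ be an algebra norm and let $B$ be compatible with it. Let $f$ be a nonconstant partial function on $m$ bits with $d=\widetilde{\deg}(f)$. If $g$ is a partial function on $\Omega$ with $\tilde A(g)\ge(\log(4m/d))^C$, then
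$$\log\tilde B(f\circ g)\ge c\,d\log\tilde A(g).$$

Theorem 1 follows from Theorem 4 and the next lemma. Over the reals, its product property is due to Lee, Shraibman and Špalek [LSŠ]. We include a proof because we need complex scalars.

**Lemma 5.** The norm $\gamma_2$ is an algebra norm for the entrywise product, and $\gamma_2^*(\phi\otimes\psi)\le\gamma_2^*(\phi)\gamma_2^*(\psi)$.

*Proof.* Submultiplicativity follows by tensoring the vectors in two factorizations. The other two algebra properties are immediate.

Write $D_a$ for the diagonal matrix with diagonal $a$. We claim that
$$\gamma_2^*(\phi)=\min\{\|a\|_2\|b\|_2:\ \phi=D_aUD_b,\ \|U\|_{\rm op}\le1\}.\tag{1}$$
Given such a factorization and vectors $u_x,v_y$ of length at most 1, Cauchy–Schwarz gives
$$\Big|\sum_{k,x,y}a_xu_x(k)\,U_{xy}\,b_yv_y(k)\Big|\le\|a\|_2\|b\|_2.$$

Conversely, $\gamma_2(M)\le1$ exactly when $M$ is the off-diagonal block of a positive semidefinite matrix with unit diagonal. So $\gamma_2^*(\phi)$ is the value of a strictly feasible semidefinite program. Its dual supplies nonnegative vectors $a,b$ with
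$$\begin{pmatrix}D_a^2&-\phi\\-\phi^\dagger&D_b^2\end{pmatrix}\succeq0,\qquad \tfrac12(\|a\|_2^2+\|b\|_2^2)=\gamma_2^*(\phi).$$
Positivity implies $\phi=D_aUD_b$ for a contraction $U$, and $\|a\|_2\|b\|_2\le\gamma_2^*(\phi)$. This proves (1). Tensoring factorizations of this form proves the product inequality. ∎

## 3. Analytic tools

Fix an algebra norm $A$ and parameters $\theta\in(0,1)$ and $\epsilon\in(0,1]$. Put $L=\log(4/\epsilon)\ge2$.

### 3.1 Families

A *family* is a bounded continuous map $F$ from the strip $\{0\le\operatorname{Re}\zeta\le1\}$ to $\mathbb C^\Omega$ that is holomorphic in the interior. The basic examples are Laurent polynomials $\sum_kp_ks^k$ in $s=\lambda^\zeta$, where $\lambda>0$.

Say that $p$ has *type* $(M_0,M_1)$ if $p=F(\theta)$ for a family with
$$\|F(it)\|_\infty\le M_0,\qquad\|F(1+it)\|_A\le M_1\qquad(t\in\mathbb R).$$
The interpolation norm $\|p\|_\theta$ is the infimum of all $M$ such that $p$ has type $(M,M)$.

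Types add under sums and multiply under products. A constant $\alpha$ has type $(|\alpha|,|\alpha|)$. Conjugation preserves types, as the family $\overline{F(\bar\zeta)}$ shows. By the maximum principle, a family witnessing type $(M,M)$ satisfies $\|F(\zeta)\|_\infty\le M$ throughout the strip. In particular, $\|p\|_\infty\le\|p\|_\theta$.

We use the finite-dimensional case of Calderón's duality theorem.

**Fact 6** ([C]; [BL, Corollary 4.5.2]). For every $\phi\in\mathbb C^\Omega$,
$$\|\phi\|_\theta^*=\inf_\Psi\ \max\Big\{\sup_t\|\Psi(it)\|_1,\ \sup_t\|\Psi(1+it)\|_A^*\Big\},$$
where $\Psi$ ranges over families with $\Psi(\theta)=\phi$.

The usual definition also requires families to vanish at infinity. Multiplying by $e^{\eta(\zeta-\theta)^2}$ and letting $\eta\downarrow0$ shows that this changes neither norm.

**Lemma 7.** If $p$ has type $(M_0,M_1)$ and $0<\delta\le M_0$, there is $p'$ with
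$$\|p-p'\|_\infty\le\delta,\qquad\|p'\|_A\le(M_0/\delta)^{1/\theta}M_1.$$

*Proof.* Let $F$ witness the type, and put $\lambda=(M_0/\delta)^{1/\theta}\ge1$. The Poisson formula for the strip gives
$$p=\int\lambda^{\zeta-\theta}F(\zeta)\,d\mu(\zeta),$$
where $\mu$ is a probability measure on the two boundary lines. Let $p'$ be the contribution of the line $\operatorname{Re}\zeta=1$. Its $A$-norm is at most $\lambda^{1-\theta}M_1$. The other line contributes at most $\lambda^{-\theta}M_0=\delta$ in the sup norm. ∎

### 3.2 Imaginary powers

All powers below use the principal logarithm, so $X^i=e^{-\arg X}e^{i\ln|X|}$. Imaginary powers are bounded on the right half-plane, a fact long used in operator theory. The next lemma shows that they are also cheap in $A$.

**Lemma 8.** Let $X=\alpha-r$, where $\alpha\in\mathbb C$ and $r\in\mathbb C^\Omega$ satisfy $\|r\|_\theta+\epsilon\le\operatorname{Re}\alpha\le4$. Then $X^i$ and $X^{-i}$ have type $(24,24L)$.

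*Proof.* We have $\|r/\alpha\|_\theta\le1-\epsilon/4$. So $r/\alpha$ has type $(1-\epsilon/8,\,1-\epsilon/8)$, witnessed by some family $F$. Define
$$H(\zeta)=\alpha^{\pm i}(1-F(\zeta))^{\pm i}=\alpha^{\pm i}\sum_{k\ge0}\binom{\pm i}k(-F(\zeta))^k.$$
The series converges uniformly, so $H$ is a family. Both $\alpha$ and every entry of $1-F(\zeta)$ have positive real part. Therefore $H(\theta)=X^{\pm i}$ and $\|H(\zeta)\|_\infty\le e^\pi<24$.

For $k\ge1$,
$$\Big|\binom{\pm i}k\Big|=\frac1k\prod_{j=1}^{k-1}\sqrt{1+j^{-2}}\le\frac{e^{\pi^2/12}}k\le\frac3k.$$
Submultiplicativity now gives
$$\|H(1+it)\|_A\le e^{\pi/2}\Big(1+3\sum_{k\ge1}\frac{(1-\epsilon/8)^k}k\Big)=e^{\pi/2}\big(1+3\ln(8/\epsilon)\big)\le24L.\qquad∎$$

We next show that imaginary powers can perform a comparison at all scales at once. Let
$$\mathcal C=\{(u_1,u_2,u_3,v)\in\mathbb R^4:\ u_1,u_2,u_3\ge0\}\setminus\{0\},$$
$$\mathcal C_\pm=\{(u_1,u_2,u_3,v)\in\mathcal C:\ \pm12(u_2-u_1+v)\ge u_1+u_2+u_3\}.$$
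On $\mathcal C$, define
$$X_0=u_1+u_2+u_3+iv,\qquad X_1=X_0+u_1,\qquad X_2=X_0+u_2.\tag{2}$$
These numbers are nonzero and have nonnegative real part. Hence
$$\Phi=\big(X_1^iX_0^{-i},\ X_2^iX_0^{-i},\ |X_0^i|^2\big)$$
is a continuous map from $\mathcal C$ to $\mathbb C^2\times\mathbb R=\mathbb R^5$.

**Lemma 9.** There is a real polynomial $W$ in five variables such that $|W\circ\Phi|\le7/6$ on $\mathcal C$ and $|W\circ\Phi\mp1|\le1/6$ on $\mathcal C_\pm$.

*Proof.* The map $\Phi$ and the sets $\mathcal C_\pm$ are invariant under positive scaling. So we may work on the compact set $K=\{\xi\in\mathcal C:|X_0|=1\}$.

The map $\Phi$ is injective on $K$. Its last coordinate is $e^{-2\arg X_0}$, which determines $X_0$. The other coordinates then determine $X_1^i$ and $X_2^i$. Since $1\le|X_j|\le2$, the modulus and phase of $X_j^i$ determine $X_j$. Finally, (2) determines $u_1,u_2,u_3,v$.

The sets $\mathcal C_+$ and $\mathcal C_-$ are disjoint, since a common point would have $u_1=u_2=u_3=0$ and then $v=0$. Thus $\Phi(K\cap\mathcal C_+)$ and $\Phi(K\cap\mathcal C_-)$ are disjoint compact sets. Choose a continuous function $\Phi(K)\to[-1,1]$ equal to $1$ on the first and $-1$ on the second. By the Weierstrass theorem, some polynomial $W$ approximates it within $1/6$. ∎

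The polynomial $W$ is fixed once and for all. It does not depend on $\Omega$, $A$, $\theta$ or $\epsilon$.

## 4. Robust symmetrization for an arbitrary gadget

**Lemma 10.** There is an absolute constant $C_0\ge1$ with the following property. If
$$\tilde A(g)>2^{C_0/\theta}L^{C_0},$$
then there are probability distributions $\nu_\pm$ on $g^{-1}(\pm1)$ such that $\nu_w=\frac{1+w}2\nu_++\frac{1-w}2\nu_-$ satisfies
$$\|\nu_w\|_\theta^*\le1+\epsilon\qquad\text{for all complex }|w|\le8.$$

*Proof.* Since $\tilde A(g)>1$, the function $g$ is nonconstant. Let $\mathcal N$ be the set of distributions on its domain that give mass $1/2$ to each of $g^{-1}(\pm1)$. For $\nu=(\nu_++\nu_-)/2\in\mathcal N$, we have $\nu_w=(1+wg)\nu$.

Put $(w_1,w_2,w_3)=(12,-12,12i)$. The function $w\mapsto\|\nu_w\|_\theta^*$ is convex and invariant under conjugation. The convex hull of $\pm12,\pm12i$ contains the disc of radius 8. So it suffices to find $\nu\in\mathcal N$ with $\max_k\|\nu_{w_k}\|_\theta^*\le1+\epsilon$. We suppose that there is none and construct a cheap approximant of $g$.

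**Step 1: minimax.** For each $\nu$,
$$\max_k\|\nu_{w_k}\|_\theta^*=\max\Big\{\operatorname{Re}\sum_{k=1}^3\langle(1+w_kg)\nu,p_k\rangle:\ \sum_{k=1}^3\|p_k\|_\theta\le1\Big\}.$$
The objective is real-bilinear, and both feasible sets are compact and convex. By the minimax theorem, a single triple $(p_1,p_2,p_3)$ makes the objective exceed $1+\epsilon$ for every $\nu\in\mathcal N$. Since $w_1,w_2$ are real, we may replace $p_1,p_2$ by their real parts. The objective is then $\langle\nu,h\rangle$, where on the domain of $g$
$$h=p_1+p_2+\operatorname{Re}p_3+12g\,(p_1-p_2-\operatorname{Im}p_3).$$

Let $h_\pm$ be the minimum of $h$ on $g^{-1}(\pm1)$. Taking $\nu$ supported on two minimizers gives $(h_++h_-)/2>1+\epsilon$. With $\kappa=(h_--h_+)/2$, it follows that
$$h+\kappa g>1+\epsilon\quad\text{on the domain of }g.\tag{3}$$

**Step 2: $g$ is a comparison.** Put
$$a_k=\|p_k\|_\theta+\epsilon/3,\qquad a=a_1+a_2+a_3\le1+\epsilon,\qquad\tau=\kappa/12+a_1-a_2.$$
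Define real functions on all of $\Omega$ by
$$u_k=a_k-\operatorname{Re}p_k,\qquad v=\tau-\operatorname{Im}p_3.$$
Since $\|p_k\|_\infty\le\|p_k\|_\theta$, each $u_k$ is positive. So $\xi=(u_1,u_2,u_3,v)$ maps $\Omega$ into $\mathcal C$. On the domain of $g$, inequality (3) gives
$$\begin{aligned}u_1+u_2+u_3&\le1+\epsilon-p_1-p_2-\operatorname{Re}p_3\\&<g\,\big(\kappa+12(p_1-p_2-\operatorname{Im}p_3)\big)\\&=12g\,(u_2-u_1+v).\end{aligned}$$
Thus $\xi$ maps $g^{-1}(\pm1)$ into $\mathcal C_\pm$. By Lemma 9, the function $q=W\circ\Phi\circ\xi$ is a $1/6$-approximant of $g$.

**Step 3: the comparison is cheap.** The quantities (2), as functions on $\Omega$, are
$$X_0=(a+i\tau)-(p_1+p_2+p_3),$$
$$X_j=(a+a_j+i\tau)-(p_1+p_2+p_3+p_j)\qquad(j=1,2).$$
All three satisfy the hypothesis of Lemma 8, which places no restriction on $\tau$. The function $q$ is a fixed polynomial in the functions $X_j^{\pm i}$ and their conjugates. It therefore has type $(M,ML^\ell)$ for absolute constants $M,\ell\ge1$.

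Apply Lemma 7 with $\delta=1/6$ and take the real part. This gives a $1/3$-approximant of $g$ whose $A$-norm is at most
$$(6M)^{1/\theta}ML^\ell\le(6M^2)^{1/\theta}L^\ell.$$
For $C_0=\max\{\ell,\log(6M^2)\}$, this contradicts the hypothesis. ∎

## 5. Proof of the composition theorem

The next statement does not involve the outer function.

**Proposition 11.** Let $A$ be an algebra norm and let $B$ be compatible with it. Let $\epsilon\in(0,1]$, and suppose that $\Gamma=\tilde A(g)\ge(\log(4/\epsilon))^{4C_0}$. Put $\theta=2C_0/\log\Gamma$. Then there are distributions $\nu_{\pm}$ on $g^{-1}(\pm1)$ with the following property.

For every $P:\Omega^m\to\mathbb R$ and every integer $k\ge0$, the function
$$S(z)=\mathbb E_{\omega\sim\nu_{z_1}\otimes\dots\otimes\nu_{z_m}}P(\omega),\qquad z\in\{\pm1\}^m,$$
is uniformly within $\frac17\,8^{-k}\Lambda$ of a real polynomial of degree at most $k$, where
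$$\Lambda=e^{\epsilon m}\|P\|_\infty^{1-\theta}\|P\|_B^\theta.$$

*Proof.* We have $\theta\le1/2$ and $2^{C_0/\theta}L^{C_0}\le\Gamma^{3/4}<\Gamma$. Take $\nu_\pm$ from Lemma 10. The function $S$ extends to the multilinear polynomial
$$S(w)=\langle\nu_{w_1}\otimes\dots\otimes\nu_{w_m},P\rangle,$$
which has real coefficients.

Fix $w\in\mathbb C^m$ with all $|w_j|\le8$. Since $1+\epsilon<e^\epsilon$, Fact 6 gives families $\Psi_j$ with
$$\Psi_j(\theta)=\nu_{w_j},\qquad\|\Psi_j(it)\|_1\le e^\epsilon,\qquad\|\Psi_j(1+it)\|_A^*\le e^\epsilon.$$
Consider the bounded holomorphic function $\zeta\mapsto\langle\bigotimes_j\Psi_j(\zeta),P\rangle$. On the left boundary its modulus is at most $e^{\epsilon m}\|P\|_\infty$. On the right boundary it is at most $e^{\epsilon m}\|P\|_B$, by compatibility. Hadamard's three-lines theorem gives $|S(w)|\le\Lambda$.

Let $S_j$ be the homogeneous part of $S$ of degree $j$. For $z\in\{\pm1\}^m$, Cauchy's estimate for $t\mapsto S(tz)$ on $|t|=8$ gives $|S_j(z)|\le8^{-j}\Lambda$. Discarding all parts with $j>k$ therefore changes $S(z)$ by at most $\frac17\,8^{-k}\Lambda$. ∎

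**Proof of Theorem 4.** Let $n=\deg_{2/3}(f)\ge1$. Composing with a fixed univariate polynomial reduces the error from $2/3$ to $1/3$, so $n\ge d/C_1$ for an absolute constant $C_1$.

Put $\epsilon=n/(4m)$. Since $\log(4m/d)\ge2$,
$$\log(4/\epsilon)\le\log(16C_1m/d)\le(\log(4m/d))^{O(1)}.$$
So Proposition 11 applies if $C$ is large enough.

Let $P$ be any $1/3$-approximant of $f\circ g$. Because $\nu_\pm$ is supported on $g^{-1}(\pm1)$, the average $S$ is a $1/3$-approximant of $f$. No polynomial of degree at most $n-1$ is within $1/3$ of $S$, since it would $2/3$-approximate $f$. Hence $\Lambda>\frac73\,8^{n-1}$. Using $\|P\|_\infty\le4/3$, we get
$$e^{n/4}\|P\|_B^\theta>\tfrac74\,8^{n-1}\ge(7/4)^n\ge e^{n/2}.$$
Therefore
$$\log\|P\|_B\ge\frac n{4\theta}\ge\frac{d\log\Gamma}{8C_0C_1}.\qquad∎$$

This also completes the proof of Theorem 1. Two other choices of norm give further results.

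**Corollary 12.** Let $f$ and $g$ be nonconstant partial functions on Boolean cubes, with $f$ on $m$ bits and $d=\widetilde{\deg}(f)$.

1. Let $\sigma(g)$ be the least Fourier $\ell_1$ norm of a $1/3$-approximant of $g$. If $\sigma(g)\ge(\log(4m/d))^C$, then $\log\sigma(f\circ g)\ge c\,d\log\sigma(g)$.
2. With no further hypothesis, $\widetilde{\deg}(f\circ g)\ge c\,\widetilde{\deg}(f)\,\widetilde{\deg}(g)$.

*Proof.* For $\lambda\ge1$, the norm $\|p\|_{A_\lambda}=\sum_T|\hat p(T)|\lambda^{|T|}$ is an algebra norm. Its dual is $\max_T\lambda^{-|T|}|\langle\phi,\chi_T\rangle|$, which is multiplicative under tensor products. So Theorem 4 applies, and $\lambda=1$ gives part 1.

For part 2, let $h$ be any nonconstant partial function on a cube. Its $1/3$-approximants form a compact set. On this set, $\sum_{|T|\ge\widetilde{\deg}(h)}|\hat p(T)|$ is positive, and hence bounded away from zero. Together with any fixed approximant of minimum degree, this shows that
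$$\lim_{\lambda\to\infty}\frac{\log\tilde A_\lambda(h)}{\log\lambda}=\widetilde{\deg}(h).$$
In particular, $g$ satisfies the hypothesis of Theorem 4 for all large $\lambda$. Divide the conclusion by $\log\lambda$ and let $\lambda\to\infty$. ∎

## 6. Matching upper bounds: proof of Theorem 2

The upper bounds are a standard application of Sherstov's robust polynomials [S13] (compare [BBGK]). His theorem states that for every $p:\{\pm1\}^m\to[-1,1]$ and $\delta>0$, there is a polynomial $r$ of degree $O(\deg p+\log(1/\delta))$ such that
$$|r(z+e)-p(z)|\le\delta\qquad\text{for all }z\in\{\pm1\}^m,\ e\in[-\tfrac13,\tfrac13]^m.$$

Apply this with $\delta=1/6$ to a $1/6$-approximant of $f$ of degree $O(d)$ with values in $[-1,1]$. We obtain $r$ of degree at most $D=\Theta(d)$. If $M$ is any $1/3$-approximant of the total matrix $G$, then
$$P(x,y)=r(M_{x_1y_1},\dots,M_{x_my_m})$$
is a $1/3$-approximant of $f\circ G$. Expanding $r$ in monomials gives
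$$\operatorname{rk}P\le\tbinom{m+D}D(\operatorname{rk}M)^D.\tag{4}$$

To bound the norm, substitute $t_j=1+(s_j+s_j^{-1})/6$ into $r(t)$. The resulting Laurent polynomial is bounded by 2 on the unit torus, so its coefficients have modulus at most 2. It is also invariant under each $s_j\mapsto s_j^{-1}$. As in the Laurent symmetrization of [AKKT, K], it follows that
$$r(t)=\sum_{k_1+\dots+k_m\le D}c_k\prod_jE_{k_j}(6t_j-6),\qquad|c_k|\le2.$$
Here $E_0=1$, and $E_k(s+s^{-1})=s^k+s^{-k}$ for $k\ge1$. By the Chebyshev recurrence, the absolute values of the coefficients of $E_k$ sum to at most $2^k$. Hence
$$\gamma_2(P)\le2\tbinom{m+D}D\big(12\gamma_2(M)+12\big)^D.\tag{5}$$
Since $\log\binom{m+D}D=O(d\log(4m/d))$, part 1 follows from (5) and Theorem 1.

For part 2, the upper bound is (4). Lee and Shraibman [LeS] proved that every total sign matrix $F$ with $b$-bit inputs satisfies
$$\Omega(\tilde\gamma_2(F)^2)\le\widetilde{\mathrm{rk}}(F)\le O(b^3\,\tilde\gamma_2(F)^6).$$
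For large $C'$, the second inequality gives $\tilde\gamma_2(G)\ge\widetilde{\mathrm{rk}}(G)^{1/12}$, so Theorem 1 applies. The first inequality, applied to $f\circ G$, then gives the lower bound. ∎

## 7. The threshold is necessary: proof of Theorem 3

**The gadget.** We use the classical Hilbert matrix argument. Let $\phi_{xy}=1/(x-y+\frac12)$. The numbers $1/(k+\frac12)$ are the Fourier coefficients of $\pi ie^{-it/2}$ on $(0,2\pi)$, so the Toeplitz matrix $\phi$ has operator norm at most $\pi$. By (1), $\gamma_2^*(\phi)\le\pi N$.

The matrix $\phi$ has the sign pattern of $\mathrm{GT}_N$, and each of its rows has $\ell_1$ norm at least $\sum_{k\le N}1/k\ge\ln N$. So every $1/3$-approximant $M$ of $\mathrm{GT}_N$ satisfies $\langle\phi,M\rangle\ge\frac23N\ln N$. This gives $\gamma_2(M)\ge\frac2{3\pi}\ln N$.

**The outer function.** Put $\beta=1/(32N^2)$. Let $Z\subseteq\{\pm1\}^m$ be a maximal set whose distinct elements satisfy $\langle z,z'\rangle\le\beta m$. Maximality and Hoeffding's inequality give the Gilbert–Varshamov bound
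$$|Z|\ge e^{\beta^2m/2}=e^{m/(2048N^4)}.$$

Let $\delta=c_1/N^5$. For a small enough absolute constant $c_1>0$, we have $\delta\ln(e/\delta)<1/(2048N^4)$. The space of multilinear polynomials of degree at most $\delta m$ then has dimension at most $(e/\delta)^{\delta m}<|Z|$. So some nonzero real function $\psi$ supported on $Z$ is orthogonal to this space.

Set $f(z)=1$ if $\psi(z)>0$, and $f(z)=-1$ otherwise. Every $1/3$-approximant $p$ of $f$ satisfies $\langle\psi,p\rangle>0$. Hence $\widetilde{\deg}(f)>\delta m$.

**Short lists.** For $a\in[-N,N]^m$, let
$$\mathcal L(a)=\{z\in Z:\langle a,z\rangle\ge m/4\},\qquad\ell=|\mathcal L(a)|.$$
As in the Johnson bound,
$$\frac{\ell m}4\le\|a\|_2\Big\|\sum_{z\in\mathcal L(a)}z\Big\|_2\le N\sqrt m\,\sqrt{\ell m+\beta\ell^2m}.$$
Squaring gives $\ell^2/16\le N^2\ell+\ell^2/32$, so $\ell\le32N^2$.

**The protocol.** Alice holds $x$ and Bob holds $y$, both in $\{1,\dots,N\}^m$. Let $z^*_j=\mathrm{GT}_N(x_j,y_j)$. Then
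$$\langle x,z^*\rangle+\langle\tfrac12\mathbf 1-y,z^*\rangle=\sum_j|x_j-y_j+\tfrac12|\ge m/2.$$
If $f(z^*)=1$, then $z^*\in Z$. In that case $z^*$ lies in Alice's list $\mathcal L(x)$ or in Bob's list $\mathcal L(\frac12\mathbf 1-y)$.

For each listed $z$ with $f(z)=1$, the players test whether $z=z^*$. They do so by a distributed Grover search [BCW] for an index $j$ with $z_j\ne z_j^*$. To implement one query, the owner of the list sends $j$, $z_j$ and their own $j$th input in superposition. The other player applies the phase and returns the registers. One search thus costs $O(\sqrt m\log m)$ qubits.

There are at most $64N^2$ candidates. Repeating each search $O(\log N)$ times makes all the tests correct simultaneously with probability at least $2/3$. The players accept exactly when some candidate passes its test. The total cost is $O(N^2\sqrt m\log^2m)$. ∎

## 8. What remains open

We have not optimized the exponent $C$, which depends on the polynomial in Lemma 9. Theorem 3 shows that no threshold $o(\log(4m/d))$ is possible. Also, when $\tilde\gamma_2(G)$ is above the threshold of Theorem 1 but subpolynomial in $m/d$, the upper bound (5) has an additional term $O(d\log(4m/d))$ that our lower bound does not match.
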